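# GEL'FAND–TSETLIN FORMULAS FOR THE FINITE GROUPS GL(n, 𝔽_q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n$ and $q$, every irreducible complex representation of ${\rm GL}(n,\mathbb F_q)$ is given by explicit unitary matrices in an orthonormal basis of Gel'fand–Tsetlin type. The matrix elements of the generators depend on at most five consecutive rows of a pattern. They are finite sums of square roots of products of $q$-numbers, multiplied by Gauss sums. The proof rests on a closed formula for a matrix which extends the Rankin–Selberg $\gamma$-factor from generic to arbitrary irreducible representations.

## 1. Introduction

The irreducible characters of $G_n={\rm GL}(n,\mathbb F_q)$ were found by Green [1] in 1955. For the symmetric, unitary and orthogonal groups much more is available: Young's orthogonal form and the Gel'fand–Tsetlin (GT) formulas [2] give the matrices of generators in every irreducible representation. To our knowledge, the corresponding problem for $G_n$ has remained open. The first obstacle is that restriction from $G_n$ to $G_{n-1}$ has multiplicities [3], so the standard chain of subgroups defines no basis.

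A similar obstacle occurs for quantum orthogonal algebras. Gavrilik and Iorgov [4] showed that the GT formalism survives there if one passes to a nonstandard chain. The matrix elements are then products of $q$-numbers read off from neighbouring rows, corrected by a factor which the naive substitution of $q$-numbers does not predict. We follow this plan for the chain

$$G_n\supset P_n\supset G_{n-1}\supset P_{n-1}\supset\dots\supset G_1\supset P_1=G_0=\{1\},\tag{1}$$

where $P_n$ consists of the matrices with last row $(0,\dots,0,1)$. By Zelevinsky [5, §13], every step of (1) is multiplicity free. The basis is thus known up to phases, and the problem is to find the action.

Several parts of the answer are known. The case $n=2$ is classical [6]. S. Gel'fand [7] described cuspidal and other generic representations by their Bessel functions. The closest work to ours is that of Ye, Soudry and Zelingher [8]–[10], who expressed the $\gamma$-factors of generic representations, and through them the Bessel functions, by Gauss sums. (Over $\mathbb R$, a link between Whittaker functions and GT formulas appears in [11].) The formulas of Hoefsmit and Wenzl [12], [13] describe the Hecke algebras, but not the action of the group. Nongeneric representations have been constructed as submodules of induced ones, see [14].

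Our aim is to give, with proof, GT formulas for all irreducible representations of $G_n$. The correcting factor turns out to be a product of Gauss sums. As in [4], the proof is reduced to one statement, proved in the Appendix. Unlike [4], we compute the matrices directly instead of verifying defining relations.

## 2. The groups $G_n$ and their subgroups $P_n$

Put $\mathbb F=\mathbb F_q$ and fix a nontrivial additive character $\psi$. Let $e_i$ be the standard basis, $e_i^*$ the coordinates, and $\mathbb F^k$ the span of $e_1,\dots,e_k$. Thus $P_n$ is the stabilizer of $e_n^*$. Let $P_n'$ be the stabilizer of $e_1$, and $\sigma_n$ the cycle $e_1\mapsto e_2\mapsto\dots\mapsto e_n\mapsto e_1$. On the upper unitriangular group $N_n$ put $\psi(u)=\psi(\sum u_{i,i+1})$. All representations are unitary.

A *colour* is a cuspidal representation $\rho$ of some $G_d$. It corresponds to a regular character $\theta$ of $\mathbb F_{q^d}^\times$: its character is $(-1)^{d-1}\sum_{i=1}^d\theta(x^{q^i})$ at elements $x$ of degree $d$. For the colour under consideration we write

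$$Q=q^d,\qquad [r]=\frac{Q^{r/2}-Q^{-r/2}}{Q^{1/2}-Q^{-1/2}}.$$

A *diagram* $\lambda$ is a finite collection of Young diagrams of different colours. The content ${\rm ct}(x)$ of a box is its column number minus its row number. Summing over boxes, put $|\lambda|=\sum d$ and $c(\lambda)=\sum d\cdot{\rm ct}(x)$. The irreducible representations $\pi_\lambda$ of $G_n$ are labelled by the diagrams with $|\lambda|=n$, the Steinberg representation being a row [15, Ch. IV]. The central character $\omega_\lambda$ is the product of $\theta|_{\mathbb F^\times}$ over the boxes, and

$$\dim\pi_\lambda=\delta(\lambda)\prod_{i=1}^n(q^i-1),\qquad \delta(\lambda)=\frac{q^{(c(\lambda)-|\lambda|)/2}}{h(\lambda)},\qquad h(\lambda)=\prod_{x\in\lambda}\bigl(Q^{{\rm hook}(x)/2}-Q^{-{\rm hook}(x)/2}\bigr).\tag{2}$$

We write $\nu\prec\lambda$ if the betweenness conditions $\lambda_1\ge\nu_1\ge\lambda_2\ge\nu_2\ge\dots$ hold for the row lengths in each colour. Then $\lambda-\nu$ denotes the multiset of colours of the boxes of $\lambda/\nu$. A multiset $X$ is identified with the diagram having one row of length $X(\rho)$ in each colour. Put $\langle X,Y\rangle=\sum_\rho d\,X(\rho)Y(\rho)$.

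We regard a representation of $G_n$ as attached to every $n$-dimensional space $V$. Parabolic induction is then the orthogonal sum

$$(\Pi\circ\Pi')(V)=\bigoplus_{U\subset V}\Pi(U)\otimes\Pi'(V/U).\tag{3}$$

The $U$-component of a vector $x$ is $x_U$, and $[U;y]$ is the vector $y$ placed in the summand $U$. The braiding $B_{\Pi,\Pi'}:\Pi\circ\Pi'\to\Pi'\circ\Pi$ sends the summand $U$ to all summands $U'$ complementary to $U$, by means of $U\cong V/U'$ and $V/U\cong U'$. It is natural, satisfies the hexagon identities, and $B_{\Pi,\Pi'}^*=B_{\Pi',\Pi}$.

We use four known results.

**(I) Restriction** ([5], [7]). For $0\le j\le n$ let $H_j$ and $H_j'$ consist of the matrices
$$\begin{pmatrix}1_j&*\\0&u\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}u&*\\0&1_j\end{pmatrix},\qquad u\in N_{n-j}.$$
Let $D_j\Pi$ and $D_j'\Pi$ be the subspaces on which these groups act by $\psi(u)$. They are modules over the upper left and the lower right $G_j$, respectively. The space $\Pi$ is the orthogonal sum of the $gD_j\Pi$ with $j<n$ and $g\in P_n/G_jH_j$. The representations of $P_n$ induced from $\pi_\nu\otimes\psi$, $|\nu|<n$, are irreducible and pairwise inequivalent. The one with $\nu=\emptyset$ is the restriction of any cuspidal representation of $G_n$. The same holds with primes.

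**(II) Whittaker vectors** ([5]). These are the vectors of $D_0\Pi$. An irreducible representation has them exactly when it is some $\pi_X$, and it is then called generic. They span a line, in which we fix a unit vector $w_X$. The representation $\pi_\lambda$ occurs in $\pi_\nu\circ\pi_X$ exactly when $\nu\prec\lambda$ and $X=\lambda-\nu$, and then once. Hence $D_j\pi_\lambda$ and $D_j'\pi_\lambda$ are sums of the $\pi_\nu$ with $\nu\prec\lambda$, $|\nu|=j$, each taken once.

For Whittaker vectors $w,w'$ of representations of $G_a,G_b$, the product has a unique Whittaker vector $w*w'$ whose component at ${\rm span}(e_{b+1},\dots,e_{a+b})$ is $q^{-ab/2}w\otimes w'$. The operation $*$ is associative. It maps the tensor product of the Whittaker spaces isometrically onto the Whittaker space of the product.

**(III) Hecke algebras** ([16], [17], [12], [13]). The representation $\pi_\lambda$ is the product (3) of its parts of one colour, taken in a fixed order. For $\rho\ne\rho'$ one has $B_{\rho',\rho}B_{\rho,\rho'}=q^{dd'}$. Further,
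$$B_{\rho,\rho}=\pm q^{d^2/2}\bigl(Q^{-1/2}p-Q^{1/2}(1-p)\bigr),$$
where $p$ projects onto the generic constituent. The copies $p_i$ of $p$ in the factors $i,i+1$ generate ${\rm End}(\rho\circ\dots\circ\rho)$. For $\lambda$ of one colour, ${\rm Hom}(\rho\circ\dots\circ\rho,\pi_\lambda)$ has a basis of mutually orthogonal coisometries $C_{\sf t}$, labelled by standard tableaux, with

$$C_{\sf t}\,p_i=\chi(r)C_{\sf t}+\sqrt{\chi(r)\chi(-r)}\;C_{{\sf t}^i},\qquad \chi(r)=\frac{[r+1]}{[2][r]}.\tag{4}$$

Here $r={\rm ct}(i+1)-{\rm ct}(i)$, and ${\sf t}^i$ is ${\sf t}$ with $i,i+1$ exchanged. The full twist of $\rho_1\circ\dots\circ\rho_s$ acts on a constituent $\pi_\lambda$ by $q^{\sum_{a<b}d_ad_b-c(\lambda)}$.

**(IV) Generic $\gamma$-factors** ([8]–[10]). Let ${\rm N},{\rm N}'$ be the norms from $\mathbb F_{q^d}\otimes\mathbb F_{q^{d'}}$ to its two factors. Summing over the units of this algebra, put

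$$\varepsilon(\rho,\rho')=(-1)^{d+d'}q^{-dd'/2}\sum_x\theta^{-1}({\rm N}x)\,\theta'({\rm N}'x)\,\psi({\rm Tr}\,x),\tag{5}$$

$$\gamma(X,Y)=\omega_Y(-1)^{|X|-1}\prod_{\rho,\rho'}\varepsilon(\rho,\rho')^{X(\rho)Y(\rho')}.\tag{6}$$

The sum in (5) is a product of ordinary Gauss sums, so $|\gamma(X,Y)|=q^{-\langle X,Y\rangle/2}$. Let $\mathcal J_X(g)=(gw_X,w_X)$ be the Bessel function, and let $|X|=n\ge1$. Then

$$\gamma(X,Y)=\begin{cases}\displaystyle\sum_{g\in G_{n-1}/N_{n-1}}\mathcal J_X(\sigma_ng)\,\overline{\mathcal J_Y(g)},&|Y|=n-1,\\[4mm] \displaystyle q^{-n/2}\sum_{g\in G_n/N_n}\psi\bigl((g^{-1})_{n1}\bigr)\,\mathcal J_X(g)\,\overline{\mathcal J_Y(g)},&|Y|=n.\end{cases}\tag{7}$$

In the notation of those papers, the product in (6) is $\varepsilon_0(\pi_X\times\pi_Y^\vee,\psi)$.

## 3. Representations of the groups $G_n$

From now on subscripts on diagrams number the rows of a pattern. A *GT pattern* is a sequence of diagrams

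$$\xi=\{\lambda_n\succ\nu_n\prec\lambda_{n-1}\succ\nu_{n-1}\prec\dots\prec\lambda_1\succ\nu_1\prec\lambda_0\},\qquad|\lambda_k|=k.\tag{8}$$

The group $G_n$ is generated by the matrices
$$z_k(t)={\rm diag}(t\,1_k,1_{n-k}),\qquad u_k^+=1+E_{k,k+1},\qquad u_k^-=1-E_{k+1,k}.$$
For given $k$ denote the rows $\lambda_{k+1},\nu_{k+1},\lambda_k,\nu_k,\lambda_{k-1}$ by $\mu,\nu,\lambda,\kappa,\tau$. Only the middle three can change, and we display only these. The action is

$$z_k(t)\,|\xi\rangle=\omega_{\lambda_k}(t)\,|\xi\rangle,\tag{9}$$

$$u_k^+\,|\nu,\lambda,\kappa\rangle=\sum_{\tilde\lambda,\tilde\kappa}\ \sum_\eta\ \overline{R^{\tilde\lambda\tau}_{\eta\tilde\kappa}}\;K^{\tilde\lambda\lambda}_{\eta\nu}\;R^{\lambda\tau}_{\eta\kappa}\ |\nu,\tilde\lambda,\tilde\kappa\rangle,\tag{10}$$

$$u_k^-\,|\nu,\lambda,\kappa\rangle=\sum_{\tilde\nu,\tilde\lambda}\ \sum_\eta\ \overline{R^{\mu\tilde\lambda}_{\eta\tilde\nu}}\;\overline{K^{\tilde\lambda\lambda}_{\eta\kappa}}\;R^{\mu\lambda}_{\eta\nu}\ |\tilde\nu,\tilde\lambda,\kappa\rangle,\tag{11}$$

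where

$$K^{\tilde\lambda\lambda}_{\eta\nu}=\left(\frac{q^k\,\delta(\lambda)\delta(\tilde\lambda)}{\delta(\eta)\delta(\nu)}\right)^{1/2}R^{\tilde\lambda\lambda}_{\eta\nu}.\tag{12}$$

The matrix $R^{\mu\lambda}$ is defined for any two diagrams with $|\mu|-|\lambda|\in\{0,1\}$. Its indices run over $I(\mu,\lambda)=\{\nu:\nu\prec\mu,\ \nu\prec\lambda\}$, and entries with other indices are zero. With ${\rm sgn}\,z=z/|z|$ and $\#$ the number of boxes,

$$R^{\mu\lambda}_{\eta\nu}={\rm sgn}\,\gamma(\mu-\nu,\lambda-\nu)\sum_{\substack{\kappa\in I(\mu,\lambda)\\ \kappa\supset\eta\cup\nu}}(-1)^{\#(\kappa/\nu)}\,q^{e(\kappa)/2}\,L_{\eta\kappa}L_{\nu\kappa}.\tag{13}$$

Here

$$L_{\nu\kappa}=\left(\frac{\delta(\nu)}{\delta(\kappa)}\Lambda(\nu,\kappa,\mu)\Lambda(\nu,\kappa,\lambda)\right)^{1/2},\qquad \Lambda(\nu,\kappa,\lambda)=\prod_{x,y}\frac{Q^{{\rm ct}(y)-{\rm ct}(x)+1}-1}{Q^{{\rm ct}(y)-{\rm ct}(x)}-1},\tag{14}$$

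$$e(\kappa)=\langle\mu-\kappa,\lambda-\kappa\rangle-|\kappa|-m(\mu,\kappa)-m(\lambda,\kappa),\qquad m(\lambda,\kappa)=c(\lambda)-c(\kappa)-c(\lambda-\kappa).\tag{15}$$

The product in (14) is over boxes $x\in\kappa/\nu$ and $y\in\lambda/\kappa$ of the same colour. Its factors are positive, since $\lambda/\nu$ is a horizontal strip. We put $L_{\nu\kappa}=0$ unless $\nu\subset\kappa$.

*Remark.* Let $\kappa/\nu$ be one box, in row $i$ of some colour. Let $k_j,l_j,l_j'$ be the lengths of row $j$ of $\kappa,\lambda,\mu$ in that colour, each diminished by $j$. For large $N$, and up to a power of $q^{1/2}$,
$$L_{\nu\kappa}^2=(Q-1)\,[k_i+N]\,\frac{\prod_{j=1}^N[l_j-k_i+1][l_j'-k_i+1]}{\prod_{j\ne i}^N[k_j-k_i][k_j-k_i+1]}.$$
This has the shape of the matrix elements in [4].

*Example.* Let $q=2$ and let $\lambda_3$ be cuspidal, of dimension 3. The three patterns have $(\lambda_2,\nu_2)=((2),(1))$, $((2),\emptyset)$ and $(\rho,\emptyset)$, where $\rho$ is the colour of degree 2. The formulas give $u_2^\pm=2v_\pm v_\pm^*-1$ with
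$$v_+=\bigl(\tfrac1{\sqrt2},\tfrac1{\sqrt6},-\tfrac1{\sqrt3}\bigr),\qquad v_-=\bigl(0,\sqrt{\tfrac23},\tfrac z{\sqrt3}\bigr).$$
The number $z=(-1\pm3\sqrt{-7})/8$ comes from Gauss sums over $\mathbb F_8$ and $\mathbb F_{64}$. Thus $|(v_+,v_-)|=\frac12$, in agreement with $(u_2^+u_2^-)^3=1$.

**Proposition.** *For every $n$, every $q$ and every diagram $\lambda_n$ with $|\lambda_n|=n$, the representation $\pi_{\lambda_n}$ has an orthonormal basis, adapted to the chain (1) and labelled by the patterns (8), in which the generators act by (9)–(15). These formulas therefore give all irreducible representations of ${\rm GL}(n,\mathbb F_q)$, each exactly once.*

*Proof.* We first fix the phases of the intertwining maps and construct two systems of embeddings. Then we treat the generators in turn.

### *Choice of phases*

For $\rho\ne\rho'$ rescale $B_{\rho,\rho'}$ so that it sends $w_\rho*w_{\rho'}$ to $w_{\rho'}*w_\rho$. The rescaled maps are unitary, and those for $(\rho,\rho')$ and $(\rho',\rho)$ are mutually inverse.

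A standard tableau ${\sf t}$ of an arbitrary diagram $\lambda$ determines a word $\rho_1,\dots,\rho_s$ of colours. Define $C_{\sf t}:\rho_1\circ\dots\circ\rho_s\to\pi_\lambda$ by sorting the word with the rescaled braidings and applying the maps of (III) in each colour. By naturality, (4) holds when $\rho_i=\rho_{i+1}$. Otherwise the rescaled braiding exchanges $C_{\sf t}$ and $C_{{\sf t}^i}$.

These operators generate all maps between products of colours, and each rule involves only the boxes $i,i+1$. So for a tableau ${\sf s}$ of shape $\lambda/\nu$ the map $C_{\sf s}=C_{\sf ts}(C_{\sf t}^*\circ1)$ does not depend on the tableau ${\sf t}$ of $\nu$. Moreover $C_{{\sf s}_1{\sf s}_2}=C_{{\sf s}_2}(C_{{\sf s}_1}\circ1)$.

Let $\nu\prec\lambda$ and $X=\lambda-\nu$. Let $\iota$ embed $\pi_X$ in the product of the colours of ${\sf s}$ by sending $w_X$ to the $*$-product of their Whittaker vectors. Put $y_{\sf s}=C_{\sf s}(1\circ\iota)$. Exchanging consecutive boxes of different colours does not change $y_{\sf s}$. For equal colours we have $p_i\iota=\iota$. Since $[r+1]+[r-1]=[2][r]$, formula (4) gives $\chi(-r)^{1/2}y_{\sf s}=\chi(r)^{1/2}y_{{\sf s}^i}$. Therefore

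$$y_{\sf s}=\left(\prod_\rho\frac1{[X(\rho)]!}\ \prod_{x\text{ before }y}\frac{[{\rm ct}(y)-{\rm ct}(x)+1]}{[{\rm ct}(y)-{\rm ct}(x)]}\right)^{1/2}A_{\lambda\nu},\tag{16}$$

where $x,y$ have the same colour and $A_{\lambda\nu}:\pi_\nu\circ\pi_X\to\pi_\lambda$ does not depend on ${\sf s}$.

For a fixed word, $\sum_{\sf s}y_{\sf s}y_{\sf s}^*$ is the multiplicity of $\pi_\lambda$ in $\pi_\nu\circ\pi_X$, which is 1. The squares of the coefficients in (16) also sum to 1. This is the identity $\sum_{w\in S_s}w\prod_{i<j}\frac{x_i-Qx_j}{x_i-x_j}=\prod_{i=1}^s\frac{1-Q^i}{1-Q}$ of [15, III.1], in which nonstandard orderings contribute zero. Hence $A_{\lambda\nu}$ is a coisometry. The common phase of the $C_{\sf t}$ of a given shape is free, and we choose it so that $A_{X\emptyset}=1$.

Let $\nu\subset\kappa\subset\lambda$ with $\nu\prec\lambda$, and now put $T=\kappa-\nu$, $X=\lambda-\kappa$. Let $\iota_{T,X}:\pi_{T+X}\to\pi_T\circ\pi_X$ send $w_{T+X}$ to $w_T*w_X$. Applying (16) to a tableau passing through $\kappa$ gives

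$$A_{\lambda\kappa}(A_{\kappa\nu}\circ1)(1\circ\iota_{T,X})=o\,A_{\lambda\nu},\qquad o=\left(\frac{h(T)h(X)}{h(T+X)}\,q^{-\langle T,X\rangle/2}\Lambda(\nu,\kappa,\lambda)\right)^{1/2}.\tag{17}$$

For $\nu\prec\lambda$, $|\lambda|=n$, $|\nu|=j$, define positive numbers by

$$\alpha_{\lambda\nu}^2=q^{m(\lambda,\nu)/2}\,\frac{h(\nu)h(\lambda-\nu)}{h(\lambda)},\qquad\beta_{\lambda\nu}^2=q^{j(n-j)-m(\lambda,\nu)}.\tag{18}$$

By (2), $\alpha_{\lambda\nu}^2=\dim\pi_\lambda/\dim(\pi_\nu\circ\pi_{\lambda-\nu})$. The double braiding of two blocks is the full twist divided by the full twists of the blocks. So by (III) it acts on $\pi_\lambda\subset\pi_\nu\circ\pi_{\lambda-\nu}$ by $\beta_{\lambda\nu}^2$. We obtain coisometries $A'_{\lambda\nu}:\pi_{\lambda-\nu}\circ\pi_\nu\to\pi_\lambda$ with

$$A_{\lambda\nu}B=\beta_{\lambda\nu}A'_{\lambda\nu},\qquad A'_{\lambda\nu}B=\beta_{\lambda\nu}A_{\lambda\nu}.\tag{19}$$

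The vector $B(w_X*w_T)$ is a multiple of $w_T*w_X$. The modulus of the factor is $q^{(|X||T|-\langle T,X\rangle)/2}$, by (III). Its phase $s(X,T)$ is multiplicative in each argument, by the hexagon identities. From (17)–(19) and naturality we get

$$A'_{\lambda\kappa}(1\circ A'_{\kappa\nu})(\iota_{X,T}\circ1)=s(X,T)\,o\,A'_{\lambda\nu}.\tag{20}$$

Finally, for $z\in\pi_\nu$ put

$$a_{\lambda\nu}z=\alpha_{\lambda\nu}^{-1}A_{\lambda\nu}[\mathbb F^j;z\otimes w_{\lambda-\nu}],\qquad a'_{\lambda\nu}z=\alpha_{\lambda\nu}^{-1}A'_{\lambda\nu}[\mathbb F^{n-j};w_{\lambda-\nu}\otimes z].\tag{21}$$

These maps embed $\pi_\nu$ in $D_j\pi_\lambda$ and $D_j'\pi_\lambda$. They are isometries: the diagonal blocks of the projection $A^*A$ in (3) are equal scalars by Schur's lemma, and the trace shows that the scalar is $\alpha^2$. The same applies to $A'$.

### *Two systems of coordinates*

Let $|\mu|=n$. We define a Hilbert space $M(\mu,\lambda)$ and coordinates $f_\nu$, $f_\nu'$ on it, where $\nu\in I(\mu,\lambda)$.

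If $|\lambda|=n-1$, then $M(\mu,\lambda)={\rm Hom}_{G_{n-1}}(\pi_\lambda,\pi_\mu)$ with $\|f\|^2={\rm tr}f^*f$. The coordinates are the scalars
$$f_\nu=a_{\mu\nu}^*\,f\,a_{\lambda\nu},\qquad f'_\nu=a'^{\,*}_{\mu\nu}\,\sigma_nf\,a'_{\lambda\nu}.$$
The group $G_{n-1}$ is transitive on $P_n/G_jH_j$. So (I) and Frobenius reciprocity give

$$f=\sum_\nu f_\nu\sum_{g\in G_{n-1}/G_{|\nu|}H_{|\nu|}}g\,a_{\mu\nu}a_{\lambda\nu}^*\,g^{-1},\tag{22}$$

with $H_{|\nu|}$ taken in $G_{n-1}$. There is a similar primed expansion of $\sigma_nf$.

If $|\lambda|=n$, then $M(\mu,\lambda)$ consists of the $G_n$-equivariant functions $f$ from covectors to ${\rm Hom}_{\mathbb C}(\pi_\lambda,\pi_\mu)$. Put
$$\|f\|^2=\sum_\ell{\rm tr}f(\ell)^*f(\ell),\qquad\hat f(v)=q^{-n/2}\sum_\ell\psi(\ell(v))f(\ell).$$
The map $f(e_n^*)$ commutes with $P_n$, and $\hat f(e_1)$ commutes with $P_n'$. For $|\nu|<n$ the coordinates are defined by
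$$f(e_n^*)\,a_{\lambda\nu}=f_\nu\,a_{\mu\nu},\qquad\hat f(e_1)\,a'_{\lambda\nu}=f_\nu'\,a'_{\mu\nu}.$$
For $\nu=\lambda=\mu$ they are the scalars $f(0)$ and $\hat f(0)$.

In both cases each system of coordinates identifies $M(\mu,\lambda)$ with $\mathbb C^{I(\mu,\lambda)}$. Counting cosets and using (2), we find

$$\|f\|^2\Big/\prod_{i=1}^{|\lambda|}(q^i-1)=\sum_\nu\delta(\nu)|f_\nu|^2=\sum_\nu\delta(\nu)|f_\nu'|^2.\tag{23}$$

Proposition A of the Appendix states that

$$\delta(\eta)^{1/2}f_\eta'=\sum_\nu R^{\mu\lambda}_{\eta\nu}\,\delta(\nu)^{1/2}f_\nu.\tag{24}$$

### *The basis and the case of $z_k(t)$*

For $|\lambda|=|\mu|-1$ let $J(\mu,\nu,\lambda)\in M(\mu,\lambda)$ have the single nonzero coordinate $f_\nu=(\delta(\lambda)/\delta(\nu))^{1/2}$. Define $J'(\mu,\nu,\lambda)$ in the same way by primed coordinates. By (23) these maps are isometries. For fixed $\mu$, the images in either family form an orthogonal decomposition of $\pi_\mu$. By (24),

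$$J(\mu,\nu,\lambda)=\sum_\eta R^{\mu\lambda}_{\eta\nu}\,J'(\mu,\eta,\lambda).\tag{25}$$

The vectors $|\xi\rangle=J(\lambda_n,\nu_n,\lambda_{n-1})\cdots J(\lambda_1,\nu_1,\lambda_0)\,1$ form an orthonormal basis adapted to (1). Formula (9) holds because $z_k(t)$ is central in $G_k$.

### *Case of $u_k^+$*

This element lies in $P_{k+1}$, so it preserves $\mu$ and $\nu$. Let $g\in G_k$. On the image of $g\,a_{\mu\nu}$ it acts by $\psi(e_k^*(g^{-1}e_k))$ if $|\nu|<k$, and trivially if $|\nu|=k$. Hence (22) gives
$$J(\mu,\nu,\tilde\lambda)^*\,u_k^+\,J(\mu,\nu,\lambda)=\frac{(q^k\delta(\lambda)\delta(\tilde\lambda))^{1/2}}{\delta(\nu)}\,\hat f(e_k),$$
where $f\in M(\tilde\lambda,\lambda)$ has the single nonzero coordinate $f_\nu=1$.

The operator $\hat f(e_k)=\sigma_k^{-1}\hat f(e_1)\sigma_k$ sends $J'(\lambda,\eta,\tau)$ to $f_\eta'J'(\tilde\lambda,\eta,\tau)$. By (24),
$$u_k^+\,J(\mu,\nu,\lambda)J'(\lambda,\eta,\tau)=\sum_{\tilde\lambda}K^{\tilde\lambda\lambda}_{\eta\nu}\,J(\mu,\nu,\tilde\lambda)J'(\tilde\lambda,\eta,\tau).$$
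Formula (10) follows from (25) and its inverse.

### *Case of $u_k^-$*

Conjugation by $\sigma_{k+1}$ turns this element into $1-E_{1,k+1}\in P'_{k+1}$. On the image of ${\rm diag}(1,g)\,a'_{\mu\eta}$ the latter acts by $\psi(-e_k^*(ge_1))$ if $|\eta|<k$, and trivially if $|\eta|=k$. By Fourier inversion,
$$J'(\mu,\eta,\tilde\lambda)^*\,u_k^-\,J'(\mu,\eta,\lambda)=\frac{(q^k\delta(\lambda)\delta(\tilde\lambda))^{1/2}}{\delta(\eta)}\,f(e_k^*),$$
where now $f$ has the single nonzero primed coordinate $f'_\eta=1$.

The operator $f(e_k^*)$ sends $J(\lambda,\kappa,\tau)$ to $f_\kappa J(\tilde\lambda,\kappa,\tau)$. Since $R$ is unitary by (23) and (24),
$$u_k^-\,J'(\mu,\eta,\lambda)J(\lambda,\kappa,\tau)=\sum_{\tilde\lambda}\overline{K^{\tilde\lambda\lambda}_{\eta\kappa}}\,J'(\mu,\eta,\tilde\lambda)J(\tilde\lambda,\kappa,\tau).$$
Together with (25) this gives (11). $\Box$

## 4. Summary and Outlook

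The GT formalism, applied to the chain (1), yields all irreducible representations of ${\rm GL}(n,\mathbb F_q)$ in matrix form. Each $u_k^\pm$ is a product of three unitary operators, each of which changes a single row. All three are expressed through one matrix $R$, a real symmetric orthogonal matrix times a diagonal matrix of normalized Gauss sums. Relation (24) is the Rankin–Selberg functional equation for an arbitrary pair of irreducible representations of $G_n\times G_n$ or $G_n\times G_{n-1}$.

In contrast to [2] and [4], the matrix elements are sums rather than single products. They do not depend on $n$, so the same formulas define unitary representations of $\bigcup_nG_n$ on infinite patterns with a fixed tail. Bases adapted to a chain are used in fast Fourier transforms on $G_n$ [18]. We have not examined whether (10) and (11) improve those algorithms.

## Appendix

We compute the matrix relating the two systems of coordinates.

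**Proposition A.** *Let $|\mu|=n$ and $|\lambda|\in\{n-1,n\}$. Then (24) holds for all $f\in M(\mu,\lambda)$, with $R^{\mu\lambda}$ given by (13).*

*Proof.* By (23), relation (24) holds with some unitary matrix $\tilde R^{\mu\lambda}$. For a generic pair, the definitions show that $\tilde R^{XY}_{\emptyset\emptyset}$ is the sum in (7). Hence

$$\tilde R^{XY}_{\emptyset\emptyset}=\gamma(X,Y).\tag{A.1}$$

We shall construct elements of $M(\mu,\lambda)$ whose two sets of coordinates are triangular in opposite directions.

### *Auxiliary elements*

Fix $\kappa\in I(\mu,\lambda)$. Put $j=|\kappa|$, $b=n-j$, $X=\mu-\kappa$ and $Y=\lambda-\kappa$. Let $f\in M(X,Y)$ have the single nonzero primed coordinate $f'_\emptyset=1$. By (A.1) and unitarity, $f_\emptyset=\overline{\gamma(X,Y)}$. We extend $f$ to an object $F$ of the same kind, acting from $\pi_\kappa\circ\pi_Y$ to $\pi_\kappa\circ\pi_X$.

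If $|\lambda|=n$, let $F(\ell)$ act on the summand $U$ by $1\otimes f(\ell)$ when $\ell|_U=0$, and by zero otherwise. Then $\hat F(v)$ acts on each summand $U$ by $q^{-j/2}\,1\otimes\hat f(v+U)$.

If $|\lambda|=n-1$, write $V=V_0\oplus\mathbb Fv$. Let $F$ send each summand $U\subset V_0$ to the summand $U\subset V$ by $1\otimes f$, using $V/U=V_0/U\oplus\mathbb Fv$. The unprimed coordinates refer to $V_0=\mathbb F^{n-1}$, $v=e_n$. The primed ones refer to $V_0={\rm span}(e_2,\dots,e_n)$, $v=e_1$.

Put $\phi=A_{\mu\kappa}FA_{\lambda\kappa}^*\in M(\mu,\lambda)$. We claim that

$$\phi_\kappa=\alpha_{\mu\kappa}\alpha_{\lambda\kappa}\,\overline{\gamma(X,Y)},\qquad \phi_\nu=0\quad\text{if }|\nu|\le j,\ \nu\ne\kappa,\tag{A.2}$$

$$\phi'_\nu=\alpha_{\mu\kappa}\alpha_{\lambda\kappa}\,q^{-(j+m(\mu,\kappa)+m(\lambda,\kappa))/2}\left(\frac{\delta(\kappa)}{\delta(\nu)}\right)^{1/2}L_{\nu\kappa}.\tag{A.3}$$

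For $b=0$ the function $\phi$ is the delta function at zero, and both claims are clear. Let $b\ge1$, put $i=|\nu|$, and take a unit vector $z\in\pi_\nu$.

### *Proof of (A.2)*

Put $x=A_{\mu\kappa}^*a_{\mu\nu}z$ and $y=A_{\lambda\kappa}^*a_{\lambda\nu}z$. Then $\phi_\nu$ is the sum of $((1\otimes f)y_U,x_U)$ over $U\subset\mathbb F^{n-1}$. Here $f$ is evaluated at $e_n^*$ if $|\lambda|=n$.

Let $r$ be minimal with $U\subset\mathbb F^r$, and suppose $r>i$. Choose $u\in U$ with $e_r^*(u)\ne0$. The transvections $v\mapsto v+t\,e_{r+1}^*(v)u$ lie in $H_i$, and $\psi$ is nontrivial on them. They act trivially on $U$ and on $V/U$, so $x_U=0$.

Thus only subspaces $U\subset\mathbb F^i$ contribute. There are none if $i<j$. If $i=j$, then $U=\mathbb F^j$, and $x_U=0$ by Schur's lemma unless $\nu=\kappa$. In that case (21) gives $x_U=\alpha_{\mu\kappa}z\otimes w_X$ and $y_U=\alpha_{\lambda\kappa}z\otimes w_Y$. This proves (A.2).

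### *Proof of (A.3)*

If $i=n$, both sides vanish because $\hat f(0)=0$. Otherwise put $k=n-i\ge1$, and now let $x=A_{\mu\kappa}^*a'_{\mu\nu}z$ and $y=A_{\lambda\kappa}^*a'_{\lambda\nu}z$. The coordinate $\phi'_\nu$ is again a sum over $U$, in which only subspaces with $e_1\notin U$ occur.

By the choice of $f$, its image in $\pi_X(V/U)$ lies in the component labelled $\emptyset$ for the stabilizer of $e_1+U$. By (I), that component is the restriction of a cuspidal representation. It therefore has no nonzero vector fixed by the unipotent radical attached to a proper subspace containing $e_1+U$. There are three kinds of subspaces $U$.

(a) $\mathbb F^k+U\ne V$. The group $1+{\rm Hom}(V/(\mathbb F^k+U),\mathbb F^k)$ fixes $x$ and acts trivially on $U$. On $V/U$ it acts as the unipotent radical attached to $(\mathbb F^k+U)/U$. So the term vanishes.

(b) $\mathbb F^k+U=V$, but $U$ is not complementary to $\mathbb F^b$. After moving $U$ by $H_i'$, we may assume that it is a coordinate subspace. It contains $e_r$ but not $e_{r+1}$ for some $r<k$. The elements $1+tE_{r,r+1}$ act trivially on $U$ and $V/U$, so $x_U=0$.

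(c) $k\ge b$ and $U$ is complementary to $\mathbb F^b$. There are $q^{j|Y|}$ such terms, since $U\subset V_0$ when $|\lambda|=n-1$. They are permuted transitively by the subgroup $H_i'$ of $G_{|\lambda|}$, which multiplies $x$ and $y$ by the same character. So all of them equal the term with $U_0={\rm span}(e_{b+1},\dots,e_n)$.

The component $x_{U_0}$ lies in $D_i'\pi_\kappa\otimes w_X$. It vanishes unless $\nu\subset\kappa$, and then $x_{U_0}=t_\mu\,a'_{\kappa\nu}z\otimes w_X$ for a scalar $t_\mu$. Define $t_\lambda$ from $y$ in the same way.

To find $t_\mu$, put $T=\kappa-\nu$, $a=j-i$ and $U_1=U_0\cap\mathbb F^k$. Consider the vector $w_T\otimes z\otimes w_X$ of $\pi_T\circ\pi_\nu\circ\pi_X$, placed at the flag $U_1\subset U_0$. We project it to $D_i'$ in two steps. Averaging over $1+{\rm Hom}(V/\mathbb F^k,\mathbb F^k)$ gives
$$q^{-bi}\,(1\circ B)\,[U_1\subset\mathbb F^k;\ w_T\otimes w_X\otimes z],$$
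by the definition of $B$. Projecting to the $\psi$-eigenspace of $N_k$ then gives, by (II),
$$q^{-bi-ab/2}\,(1\circ B)(\iota_{T,X}\circ1)\,[\mathbb F^k;\ w_{T+X}\otimes z].$$
By (19), the hexagon identity and (17),
$$A_{\mu\kappa}(A'_{\kappa\nu}\circ1)(1\circ B)(\iota_{T,X}\circ1)=\beta_{\kappa\nu}^{-1}A_{\mu\kappa}(A_{\kappa\nu}\circ1)(1\circ\iota_{T,X})B=\frac{\beta_{\mu\nu}}{\beta_{\kappa\nu}}\,o\,A'_{\mu\nu}.$$
Take the scalar product with $a'_{\mu\nu}z$ and use (21). We obtain

$$t_\mu=q^{-bi-ab/2}\,\frac{\alpha_{\mu\nu}\beta_{\mu\nu}}{\alpha_{\kappa\nu}\beta_{\kappa\nu}}\,o=q^{-(bj+m(\mu,\kappa))/2}\,\alpha_{\mu\kappa}\,\Lambda(\nu,\kappa,\mu)^{1/2}.\tag{A.4}$$

The second equality follows from (17), (18) and $m(\mu,\nu)=m(\mu,\kappa)+m(\kappa,\nu)-\langle T,X\rangle$. The same formula holds for $t_\lambda$, with $|Y|$ in place of $b$.

Now $\phi_\nu'=q^{bj-j/2}t_\mu t_\lambda$ if $|\lambda|=n$, and $\phi'_\nu=q^{(b-1)j}t_\mu t_\lambda$ if $|\lambda|=n-1$. In both cases this is (A.3).

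### *Triangular factorization*

Order $I(\mu,\lambda)$ compatibly with size. Then $L=(L_{\nu\kappa})$ is upper unitriangular. As $\kappa$ varies, (A.2) and (A.3) say that

$$\tilde R=L\,\Delta\,W,\qquad\Delta={\rm diag}\bigl(q^{e(\kappa)/2}\,{\rm sgn}\,\gamma(\mu-\kappa,\lambda-\kappa)\bigr),\tag{A.5}$$

with $W$ lower unitriangular. Here we used $|\gamma(X,Y)|=q^{-\langle X,Y\rangle/2}$.

Repeat the construction with $\pi_\kappa$ as the right factor, that is, with subspaces and quotients exchanged by passing to dual spaces. This exchanges the primed and unprimed objects. Relations (19) and (21) are symmetric under the exchange, while (17) is replaced by (20). So the only change in (A.4) is the phase $s(X,T)$.

We get $\tilde R^{-1}=L'\Delta'W'$, with factors of the same shapes and $L'_{\nu\kappa}=L_{\nu\kappa}\,\overline{\zeta(\kappa-\nu)}$, where $\zeta(T)=s(Y,T)/s(X,T)$. The function $\zeta$ is multiplicative in $T$. It depends on $X,Y$ only through the difference $X-Y$ of their multiplicity functions, which is the same for all $\kappa$.

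By unitarity $\tilde R=W'^*\Delta'^*L'^*$. This is a second factorization of the form (A.5), and such a factorization is unique. Hence $W=L'^*$, that is,

$$\tilde R_{\eta\nu}=\sum_\kappa q^{e(\kappa)/2}L_{\eta\kappa}L_{\nu\kappa}\ \zeta(\kappa-\nu)\,{\rm sgn}\,\gamma(\mu-\kappa,\lambda-\kappa).\tag{A.6}$$

### *The phases*

It remains to prove that, for every colour $\rho$ and all multisets $X,Y$ with the given difference,

$$\zeta(\rho)\,{\rm sgn}\,\gamma(X,Y)=-\,{\rm sgn}\,\gamma(X+\rho,Y+\rho).\tag{A.7}$$

Substituting $-x$ for $x$ in (5) gives $\overline{\varepsilon(\rho,\rho')}=\omega_\rho(-1)^{d'}\omega_{\rho'}(-1)^d\,\varepsilon(\rho',\rho)$. So by (6), adding $\rho'$ to both $X$ and $Y$ multiplies $\gamma(X+\rho,Y+\rho)/\gamma(X,Y)$ by $|\varepsilon(\rho,\rho')|^2>0$. We may therefore assume that $X$ and $Y$ have no common colour.

Then $I(X+\rho,Y+\rho)=\{\emptyset,\rho\}$. Put $\gamma_1=\gamma(X+\rho,Y+\rho)$. For this pair, (A.1) and (A.6) give
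$$\gamma_1=\frac1{\overline{\gamma_1}}+C\,\zeta(\rho)\,{\rm sgn}\,\gamma(X,Y),\qquad C>0.$$
Since $|\gamma_1|<1$, the number $\gamma_1-1/\overline{\gamma_1}$ is a negative multiple of $\gamma_1$. This proves (A.7).

Applying (A.7) once for each box of $\kappa/\nu$ turns (A.6) into (13). $\Box$
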